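# Optimal gradient integrability for minimizing multiple-valued maps into Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bouafia, De Pauw and Goblet solved the Dirichlet problem for the $p$-energy of $Q$-valued maps from a ball of $\mathbb R^m$ into $\ell_2$, with Lipschitz data. We show that every solution is Hölder continuous up to the boundary. For $p=2$ we show that its gradient lies in weak $L^{2Q/(Q-1)}$ on the whole ball, and that its singular set is countably $(m-2)$-rectifiable. The underlying interior gradient estimate is optimal in every dimension $m\ge2$, and its constant depends only on $m$ and $Q$.

## 1. Introduction

Let $\mathcal A_Q$ be the space of unordered $Q$-tuples in $\ell_2$, with the metric
$$\mathcal G(S,T)^2=\min_{\sigma\in S_Q}\sum_i|S_i-T_{\sigma(i)}|^2 .$$
Let $U$ be the unit ball of $\mathbb R^m$, $m\ge2$. The main theorem of [BDG] says that, for $1<p<\infty$ and Lipschitz $g:\partial U\to\mathcal A_Q$, the problem
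$$\text{minimize }\int_U|Du|^p\quad\text{among }u\in W^{1,p}(U,\mathcal A_Q)\text{ with trace }g \tag{P}$$
has a solution.

**Previous results.** For the target $\ell_2$, Bouafia, De Pauw and Wang [BDW] proved interior Hölder continuity. Guo and Wenger [GW] proved existence, for the Reshetnyak and Korevaar–Schoen energies, in a large class of non-locally compact metric spaces.

More is known when $p=2$ and the target is $\mathbb R^n$.

- The singular set has dimension at most $m-2$ (Almgren [A]; see [DS1]). It is countably $(m-2)$-rectifiable (De Lellis, Marchese, Spadaro and Valtorta [DMSV]).
- Hirsch [H] proved Hölder continuity up to the boundary.
- De Lellis and Spadaro [DS2] proved that $Du\in L^s_{\rm loc}$ for some unspecified $s=s(m,n,Q)>2$. Spadaro [S] gave another proof and, **for $m=2$**, obtained the optimal range $s<2Q/(Q-1)$.

**New results.** For $Q\ge2$ put
$$q=q_Q=\frac{2Q}{Q-1}.$$

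**Theorem A.** *Let $1<p<\infty$ and let $g$ be $L$-Lipschitz. Then (P) has a solution, and every solution $u$ has the following properties.*

1. *$\mathcal G(u(x),u(y))\le CL|x-y|^\alpha$ on $\overline U$. If $p\le m$, then also $\|Du\|_{L^{p_1}(U)}\le CL$. Here $\alpha>0$, $p_1>p$ and $C$ depend only on $m,p,Q$.*
2. *If $p=2$ and $Q\ge2$, then for all $\lambda>0$,*
$$|\{x\in U:|Du|>\lambda\}|\le C(m,Q)\,(L/\lambda)^{q}.$$

Below, a *minimizer* is a map in $W^{1,2}_{\rm loc}$ whose 2-energy cannot be decreased by a compactly supported modification.

**Theorem B.** *Let $Q\ge2$ and let $u:B_{2r}\to\mathcal A_Q$ be a minimizer. Then for all $\lambda>0$,*
$$r^{-m}|\{x\in B_r:|Du|>\lambda\}|\le C(m,Q)\,\lambda^{-q}\Big(r^{-m}\int_{B_{2r}}|Du|^2\Big)^{q/2}.$$
*In particular, $Du\in L^s_{\rm loc}$ for every $s<2Q/(Q-1)$.*

A point is *regular* if near it $u=\sum_i[\![h_i]\!]$, where the $h_i$ are harmonic and any two are either identical or nowhere equal. All other points are *singular*.

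**Theorem C.** *The singular set of a minimizer with values in $\mathcal A_Q$ is countably $\mathcal H^{m-2}$-rectifiable. In particular, its Hausdorff dimension is at most $m-2$.*

**Sharpness.** The map $u(x)=\sum_{\zeta^Q=x_1+ix_2}[\![\zeta]\!]$ is a minimizer [A, S], and $|Du|^q=c\,(x_1^2+x_2^2)^{-1}$. So in every dimension the decay $\lambda^{-q}$ in Theorem B is attained, and $Du\notin L^q_{\rm loc}$. The same map shows that Theorem C is sharp, and that Theorem A(2) is sharp for $m=2$.

A minimizer with values in $\mathbb R^n$ is also a minimizer with values in $\ell_2$. To my knowledge, Theorem A(2), and Theorem B for $m\ge3$, are new even for finite-dimensional targets, and even without the endpoint. Theorems A(1) and C extend the results above to Hilbert targets, and A(1) also to $p\ne2$. No optimal exponent is claimed for $p\ne2$.

**Method.** Section 4 follows the packing method of Naber and Valtorta [NV], used for $Q$-valued maps in [DMSV]. Packing alone does not give Theorem B, because a frequency slightly below $1/Q$ over many scales would make the gradient too large. The main new step, Lemma 5.2, bounds this deficit *linearly* by frequency drops. Section 6 feeds this into a weighted covering argument.

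## 2. Preliminaries

Write $0$ for $Q[\![0]\!]$, and $|T|=\mathcal G(T,0)$. Let $P_n$ be the projection of $\ell_2$ onto the first $n$ coordinates.

A map $u$ is in $W^{1,p}$ if $|u|\in L^p$ and the maps $P_nu$ are in Almgren's $W^{1,p}$ with bounded energies. Then $|DP_nu|\uparrow|Du|$. This agrees with the definition in [BDG], by 4.4.8 and 4.6.4 there. The chain rule, slicing, gluing along traces and lower semicontinuity therefore carry over from finite dimensions.

After numbering the values measurably, we regard $u$ and $\partial_ju$ as $\ell_2^Q$-valued functions. Their norms and inner products do not depend on the numbering.

We use the following known results.

**(K1)** [BDG, 2.4.3, 4.6.2] An $L$-Lipschitz map from a closed subset of $\mathbb R^m$ to $\mathcal A_Q$ has a $C(m,Q)L$-Lipschitz extension. Let $K$ be convex, with diameter and inradius comparable to $r$, and let $u\in W^{1,p}(K)$ and $1\le s\le p$. Then $\|\mathcal G(u,T)\|_{L^s(K)}\le Cr\|Du\|_{L^s(K)}$ for some $T$.

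**(K2)** [BDG, 3.3.4–3.3.6] The space of $Q$-tuples in $\mathbb R^n$ has a bi-Lipschitz embedding $\xi$ onto a Lipschitz retract of a Euclidean space, with $|\xi(u)|=|u|$ and $|\partial_e\xi(u)|=|\partial_eu|$. The constants depend on $n$ and $Q$.

**(K3)** [BDW, Theorem 1.1, in scale-invariant form] If $u$ minimizes the $p$-energy on $B_{2r}$, then for $x,y\in B_r$,
$$\mathcal G(u(x),u(y))\le C\Big(\frac{|x-y|}r\Big)^\alpha\Big(r^{p-m}\int_{B_{2r}}|Du|^p\Big)^{1/p},$$
where $C$ and $\alpha>0$ depend only on $m,p,Q$.

**(K4)** [BDW, Theorem 3.1, with one map constant] Let $1<p\le m$, $0<\eta<1$ and $T\in\mathcal A_Q$. Every $f\in W^{1,p}(\partial B_1,\mathcal A_Q)$ has an extension to $B_1$ with $p$-energy at most $\eta\int|Df|^p+C(\eta,m,p,Q)\int\mathcal G(f,T)^p$.

**(K5)** For $1\le k<m$ and a measure $\mu$, put
$$\beta^2(x,t)=\inf_\Pi\ t^{-k-2}\int_{B_t(x)}\operatorname{dist}(y,\Pi)^2\,d\mu(y),$$
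where $\Pi$ ranges over affine $k$-planes.

- (a) [M, Theorem 1.1], refining [NV]. Let $\mu=\sum\sigma_x^k\delta_x$ for disjoint balls $B_{\sigma_x}(x)\subset B_2$. Suppose that $\int_{B_t(z)}\int_0^t\beta^2(x,s)\frac{ds}s\,d\mu(x)\le Jt^k$ whenever $B_t(z)\subset B_2$. Then $\mu(B_1)\le C(m)\max(1,\sqrt J)$.
- (b) [AT] Let $S$ be Borel with $\mathcal H^k(S)<\infty$, and let $\mu=\mathcal H^k|_S$. If $\int_0^1\beta^2(x,s)\frac{ds}s<\infty$ for $\mu$-a.e. $x$, then $S$ is countably $\mathcal H^k$-rectifiable.

**Existence.** For completeness, here is a short proof. By (K1) the infimum in (P) is at most $CL^p$. A minimizing sequence $u_j$ is bounded in $L^p$, by the scalar Poincaré inequality for $|u_j|$. By finite-dimensional compactness, along a subsequence $P_nu_j\to v_n$ in $L^p$ for every $n$.

The map $v_n$ has trace $P_ng$ and energy at most the infimum, and $P_nv_{n+1}=v_n$. For a.e. $x$ we have $\sup_n|v_n(x)|<\infty$, and König's lemma gives compatible numberings of the tuples $v_n(x)$. These define a map $u$ with $P_nu=v_n$ for all $n$, and $u$ solves (P).

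**Splitting.** If the support of $T$ has diameter $d>0$, it divides into two groups at distance at least $d/Q$. On a set where $\mathcal G(u,T)\le d/(8Q)$, the map $u$ therefore *splits* as $u'\oplus u''$. The two parts have fewer values and disjoint supports, and squared distances and 2-energies add. If $u$ minimizes the 2-energy, so do $u'$ and $u''$.

## 3. Frequency, compactness and cones

In Sections 3–7 we take $p=2$ and $Q\ge2$. Constants depend only on $m,Q$ unless indicated. Adding a dummy variable preserves minimality, so we assume $m\ge3$ and put $k=m-2$.

The barycenter $\bar u$ of a minimizer is harmonic and $u-\bar u$ is a minimizer, because $|Du|^2=Q|D\bar u|^2+|D(u-\bar u)|^2$. So we also assume that $u$ is *centered*, meaning $\bar u=0$.

Let $P$ be an orthogonal projection, and let $\phi$ and $X$ be compactly supported and Lipschitz. The variations $u+t\phi Pu$ and $u\circ(\mathrm{id}+tX)$ give
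$$\int\phi|DPu|^2=-\int\langle Pu,\nabla\phi\cdot DPu\rangle,\tag{1}$$
$$\int|Du|^2\operatorname{div}X=2\int\sum_{i,j}\langle\partial_iu,\partial_ju\rangle\,\partial_iX^j.\tag{2}$$
From (1) we get Caccioppoli's inequality $\int\phi^2|DPu|^2\le4\int|\nabla\phi|^2|Pu|^2$.

Put $E_xu(y)=(y-x)\cdot Du(y)$. We use the following version of Almgren's frequency:
$$H(x,r)=r^{-m}\!\int_{B_r(x)}\!|u|^2,\qquad I(x,r)=r^{-m}\!\int_{B_r(x)}\!\langle u,E_xu\rangle,\qquad N=\frac IH .$$
Scaling gives $r\partial_rH=2I$. With $\phi=\frac12(r^2-|y-x|^2)_+$, identity (1) gives $I=r^{-m}\int\phi|Du|^2$. Then (2) with $X=\phi\,(y-x)$ gives $r\partial_rI=2r^{-m}\int_{B_r(x)}|E_xu|^2$. Hence
$$r\partial_r\log H=2N,\qquad r\partial_rN=2\,\frac{\min_c\int_{B_r(x)}|E_xu-cu|^2}{\int_{B_r(x)}|u|^2},\tag{3}$$
and the minimum is attained at $c=N(x,r)$.

So $N$ is nonnegative and nondecreasing in $r$. Also $H(x,s)\ge(s/r)^{2N(x,r)}H(x,r)$ for $s\le r$. It follows that a nonzero minimizer on a connected set has $H>0$ on every ball.

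Define
$$u_{x,t}(y)=\frac{u(x+ty)}{H(x,t)^{1/2}},\qquad W(x,t)=N(x,4t)-N(x,2t).$$
Integrating (3), and telescoping, we obtain
$$\int_{B_{2t}(x)}|E_xu-N(x,2t)u|^2\le W(x,t)\int_{B_{4t}(x)}|u|^2,\tag{4}$$
$$\int_\sigma^tW(x,s)\frac{ds}s\le N(x,4t)-N(x,\sigma).\tag{5}$$

**Lemma 3.1.** *There is $\varepsilon_0\in(0,\frac1{2Q})$ such that, if $N(x,r)\le\varepsilon_0$, then $u(x)\ne0$ and $u$ splits on $B_{r/4}(x)$.*

*Proof.* Let $\omega$ be the oscillation of $u$ on $B_{r/4}(x)$. By (K3) and (3),
$$\omega^2\le CI(x,r)\le C\varepsilon_0H(x,r/4)\le C\varepsilon_0(|u(x)|+\omega)^2.$$
For small $\varepsilon_0$ this gives $\omega\le C\sqrt{\varepsilon_0}\,|u(x)|$. In particular $u(x)\ne0$, as $H>0$. Since $u(x)$ is centered, its support has diameter at least $|u(x)|/\sqrt Q$, so $u$ splits. ∎

Two maps are *congruent* if they differ by a linear isometry between the closed spans of their values. Congruence preserves minimality, because orthogonal projections do not increase energy.

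**Lemma 3.2.** *Let $u_j$ be minimizers on a ball $B$, bounded in $L^2(B)$.*

*(a) After passing to a subsequence and to congruent maps, $u_j$ converges locally uniformly.*

*(b) Every locally uniform limit $v$ is a minimizer. If $v\not\equiv0$, the frequencies converge locally uniformly in $(x,r)$, $r>0$.*

*(c) Let $X_j\to X$ be affine vector fields and $c_j\to c$. If $X_j\cdot Du_j-c_ju_j\to0$ in $L^2(B')$ for a ball $B'\subset B$, then $X\cdot Dv=cv$ on $B'$.*

*Proof.* (a) Caccioppoli's inequality and (K3) give local boundedness and equicontinuity. List the values of $u_j$ at the points of a fixed countable dense set as $a^j_1,a^j_2,\dots$. By Gram–Schmidt we may assume $a^j_l\in\mathbb R^l$. A diagonal subsequence converges on the dense set, hence locally uniformly.

(c) Apply weak lower semicontinuity to $\xi(P_nu_j)$. By (K2), composing with $\xi$ preserves the quantity $|X\cdot Du-cu|$.

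(b) The frequency is determined by integrals of $|u|^2$ over a ball and its boundary, so it converges.

Let $v'$ agree with $v$ outside $B_R$, where $B_R\Subset B_{R_1}\Subset B_{R_2}\Subset B$ are concentric. Fix $\eta>0$. On a compact subset of $B$, the values of all the $u_j$ lie in one compact subset of $\ell_2$. By Caccioppoli's inequality, $(1-P_n)u_j\to0$ in $W^{1,2}(B_{R_2})$ as $n\to\infty$, uniformly in $j$. Take a smooth $\chi$ that vanishes on $B_{R_1}$ and equals $1$ near $\partial B_{R_2}$. Fix $n$ so that $\chi(1-P_n)u_j$ has energy at most $\eta$ on $B_{R_2}$ for all $j$.

By pigeonholing, there is an annulus $B_b\setminus B_a\subset B_{R_1}\setminus B_R$ on which $v$ and a subsequence of the $u_j$ have energy as small as we wish. On it, interpolate linearly between $\xi(P_nv)$ and $\xi(P_nu_j)$, and apply the retraction of (K2). Since $n$ is fixed, we can arrange that the result has energy at most $\eta$ for large $j$.

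Compare $u_j$ with the map equal to $P_nv'$ on $B_a$, to this interpolation on the annulus, and to $P_nu_j+\chi(1-P_n)u_j$ on $B_{R_2}\setminus B_b$. We get
$$\int_{B_a}|Du_j|^2\le\int_{B_a}|Dv'|^2+2\eta .$$
Hence $\int_{B_R}|Dv|^2\le\int_{B_R}|Dv'|^2+2\eta$, and $\eta$ is arbitrary. ∎

A *cone* is a nonzero centered minimizer $v$ on $\mathbb R^m$ that is homogeneous of some degree $\alpha>0$ about a point, its vertex. Lemma 3.1 gives $\alpha>\varepsilon_0$. Its *spine* is the subspace $V=\{e:\partial_ev=0\}$.

If $N(x,s)=N(x,r)>0$ for some $s<r$, then (3) shows that $u$ agrees on $B_r(x)$ with a cone with vertex $x$.

**Lemma 3.3.** *Let $v$ be a cone of degree $\alpha$ with vertex $x$.*

*(a) If $\partial_ev=cv$ near $x$, then $c=0$ and $e\in V$. Consequently, if $E_{x'}v=\alpha'v$ near $x$, then $\alpha'=\alpha$ and $x'-x\in V$.*

*(b) $\dim V\le m-2$.*

*Proof.* (a) The integrals of $|\partial_ev|^2$ and $|v|^2$ over $B_s(x)$ scale with different powers of $s$. For the second statement, use $E_x-E_{x'}=\partial_{x'-x}$.

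(b) Otherwise $v(t,y)=v(t)$ on $\mathbb R\times\mathbb R^{m-1}$, with $v(0)=0$. Put $S=v(-1)$ and $T=v(1)$. The energy of $v$ on $[-1,1]$ is at least $|S|^2+|T|^2>0$. Since $S,T$ are centered, averaging over permutations gives $\mathcal G(S,T)^2\le|S|^2+|T|^2$. So replacing $v$ on $[-1,1]$ by the constant-speed geodesic from $S$ to $T$ at least halves this energy.

Make this replacement for $|y|<R$. To remove the jump, multiply by $1-\chi(t)(1-||y|-R|)_+$, where $\chi$ is a cutoff equal to $1$ on $[-1,1]$. The gain is at least $cR^{m-1}$ and the cost is $O(R^{m-2})$. This contradicts minimality. ∎

## 4. Packing and the singular set

Put
$$\tau_{x,t}(e)=\min_c\|\partial_eu_{x,t}-cu_{x,t}\|^2_{L^2(B_1)}.$$
Let $\mu$ be a finite measure, and let $\bar y$ be its barycenter on $B_t(x)$. Let $\lambda_1\ge\dots\ge\lambda_m$ and $e_1,\dots,e_m$ be the eigenvalues and orthonormal eigenvectors of
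$$t^{-k-2}\int_{B_t(x)}(y-\bar y)\otimes(y-\bar y)\,d\mu(y).$$
Then $\beta^2(x,t)=\lambda_{k+1}+\lambda_{k+2}$.

**Lemma 4.1.** *If $N(x,8t)\le\Lambda$, then for every $i$,*
$$\lambda_i\,\tau_{x,t}(e_i)\le C_\Lambda t^{-k}\int_{B_t(x)}W(y,t)\,d\mu(y).\tag{6}$$
*There is $\delta_0(\Lambda)>0$ such that, if also $N(x,t)\ge\varepsilon_0$ and $N(x,8t)-N(x,t)\le\delta_0$, then*
$$\beta^2(x,t)\le C_\Lambda t^{-k}\int_{B_t(x)}W(y,t)\,d\mu(y).\tag{7}$$

*Proof.* Normalize $x=0$, $t=1$, $H(0,1)=1$, and let $\|\cdot\|$ be the $L^2(B_1)$ norm. For $y\in B_1$ put $Z_y=E_yu-N(y,2)u$. By (4), $\|Z_y\|^2\le C_\Lambda W(y,1)$. For some constant $c$,
$$\int_{B_1}\big((y-\bar y)\cdot e_i\big)Z_y\,d\mu(y)=-\lambda_i\partial_{e_i}u-cu.$$
Cauchy–Schwarz gives $\lambda_i^2\tau(e_i)\le\lambda_i\int_{B_1}\|Z_y\|^2d\mu$, which is (6).

For small $\delta_0$ we have $\sum_{i\le k+1}\tau(e_i)\ge c_\Lambda>0$. Otherwise Lemmas 3.2 and 3.3(a) would produce a cone with $m-1$ orthonormal vectors in its spine, contrary to Lemma 3.3(b). So (6) bounds $\lambda_{k+1}$, and (7) follows. ∎

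**Lemma 4.2.** *There are $\delta_1(\Lambda)>0$ and $C_0(m)$ with the following property. Let $F$ be a finite set of diameter at most $R$, and let the balls $B_{\sigma_x}(x)$, $x\in F$, be disjoint, with $\sigma_x\le R$. Suppose that for all $x\in F$,*
$$\varepsilon_0\le N(x,\sigma_x)\le N(x,32R)\le\min\{\Lambda,\ N(x,\sigma_x)+\delta_1\}.$$
*Then $\mu=\sum\sigma_x^k\delta_x$ satisfies $\mu(B_t(x))\le C_0t^k$ for all $x\in F$ and $t\ge\sigma_x$.*

*Proof.* Let $M<\infty$ be the supremum of $t^{-k}\mu(B_t(x))$ over these $x$ and $t$. Only $t\le2R$ matters. For every $z$ and $t$,
$$\mu\{y\in B_{2t}(z):\sigma_y\le t\}\le M(4t)^k.\tag{8}$$
If $x,y\in F$ are distinct and $|x-y|<s$, then $\sigma_x,\sigma_y<s$. In particular, $\beta(x,s)=0$ for $s\le\sigma_x$.

For $t\le4R$, we use (7), Fubini's theorem, (5) and (8) to get
$$\int_{B_t(z)}\int_0^t\beta^2\,\frac{ds}s\,d\mu\le C_\Lambda M\int_{\{y\in B_{2t}(z):\,\sigma_y\le t\}}\int_{\sigma_y}^tW(y,s)\frac{ds}s\,d\mu(y)\le C_\Lambda M^2\delta_1t^k.$$
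For $\sigma_x\le t\le2R$, the balls with centers in $B_t(x)$ lie in $B_{2t}(x)$. Applying (K5a) to them gives $M\le C(m)\max(1,C_\Lambda M\sqrt{\delta_1})$. For small $\delta_1$ this forces $M\le C(m)$. ∎

**Proof of Theorem C.** We use induction on $Q$, the case $Q=1$ being trivial. We may assume that $u$ is centered and nonzero on a ball. Near a point where $u\ne0$ it splits, so by induction it suffices to treat the set $\{u=0\}$.

On this set $N>\varepsilon_0$ at all scales, by Lemma 3.1. So it is a countable union of Borel sets $S$, each with its own $R$ and $\Lambda$, such that $\operatorname{diam}S\le R$ and
$$N(x,32R)\le\min\{\Lambda,\ N(x,0+)+\delta_1(\Lambda)\}\qquad(x\in S).$$
Lemma 4.2, applied with equal radii tending to $0$, gives $\mathcal H^k(S\cap B_t(x))\le Ct^k$. For $\mu=\mathcal H^k|_S$, estimates (7) and (5) and Fubini's theorem give $\int\int_0^R\beta^2\frac{ds}s\,d\mu<\infty$. Now apply (K5b). ∎

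## 5. The critical cones

A *model* is a cone of degree $1/Q$ whose spine has codimension $2$. Its *axis* is the translate of its spine through the vertex.

**Lemma 5.1.** *(a) In suitable coordinates a model has the form $\sum_{\zeta^Q=x_1+ix_2}[\![a\operatorname{Re}\zeta+b\operatorname{Im}\zeta]\!]$ with $a,b\in\ell_2$. Off its axis it has $Q$ distinct values, which a turn around the axis permutes cyclically.*

*(b) There is $\gamma=\gamma(m,Q)>0$ such that every cone that is not a model satisfies $d-q+q\alpha\ge\gamma$. Here $\alpha$ is its degree and $d$ is the codimension of its spine.*

*Proof.* Put the vertex at $0$.

Suppose $d=2$. The singular set is invariant under dilations and under translations along $V$, so by Theorem C it lies in $V$. The distinct values over the unit circle of $V^\perp$ therefore form a covering of that circle. A component of degree $n\le Q$ is a $2\pi n$-periodic curve $f$ with $f''+\alpha^2f=0$. Some such $f$ is nonzero, so $n\alpha$ is an integer.

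Hence either $\alpha=1/Q$ and $n=Q$, which gives (a), or $\alpha\ge1/(Q-1)$. In the second case $2-q+q\alpha=q(\alpha-1/Q)$ is bounded below by a positive constant.

If $d\ge3$ and $Q\ge3$, then $q\le3$, so $d-q+q\alpha\ge q\varepsilon_0$.

For $Q=2$ we have $q=4$, and it suffices to show that $\alpha\ge1/2$. This is a standard dimension reduction. Suppose cones of degree below $1/2$ exist, and choose one, $v$, with spine of largest dimension. Then $d\ge3$.

Suppose $v(x)=0$ for some $x\notin V$. The growth of $v$ at infinity gives $N(x,t)\le\alpha$ for all $t$. So, as $t\to0$, a subsequence of $v_{x,t}$ converges to a cone of degree $N(x,0+)\in[\varepsilon_0,\alpha]$. Since $(x+ty)\cdot Dv_{x,t}=t\alpha v_{x,t}$, its spine contains $V+\mathbb Rx$. This contradicts the choice of $v$.

So $v\ne0$ on the simply connected set $\mathbb R^m\setminus V$, and there $v=[\![f]\!]+[\![-f]\!]$ with $f$ harmonic. The set $V$ is removable for $f$, so $\alpha$ is an integer. This is a contradiction. ∎

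Let $\mathcal M$ be the set of models with axis through $0$ and unit norm in $L^2(B_1)$. By Lemmas 5.1(a) and 3.2(b), it is compact modulo orthogonal maps of $\ell_2$. Call $(x,r)$ *$\varepsilon$-cylindrical* if a map congruent to $u_{x,r/2}$ is uniformly $\varepsilon$-close on $B_1$ to an element of $\mathcal M$.

**Lemma 5.2.** *For every $\delta\in(0,\frac1{2Q})$ there is $\varepsilon>0$ such that the following hold whenever $(x,r)$ is $\varepsilon$-cylindrical.*

*(a) $|N(x,t)-1/Q|\le\delta$ for $2^{-10}r\le t\le r/4$.*

*(b) For $2^{-10}r\le t\le r/32$ and any orthonormal $e_1,\dots,e_k$,*
$$\frac1Q-N(x,t)\le C(m,Q)\Big(W(x,t)+\sum_{i=1}^k\tau_{x,t}(e_i)\Big).\tag{9}$$

*Proof.* Part (a) follows from the compactness of $\mathcal M$ and the convergence of frequencies.

For (b), replace $u$ by $u_{x,t}$, so that $N(0,8)\le1$. Write
$$N=N(0,1),\qquad h=|u|^2,\qquad Z=E_0u-Nu,$$
and let $\|\cdot\|$ be the $L^2(B_1)$ norm. By (4) and the minimizing property of $N$ in (3), $\|Z\|^2\le CW(0,1)$.

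*Step 1: $\|\partial_eu\|^2\le C(\tau(e)+\|Z\|^2)$ for unit vectors $e$.*

Write $\partial_eu=cu+\zeta$ with $\|\zeta\|^2=\tau(e)$ and $|c|\le\|Du\|\le C$. Then
$$(\partial_e-2c)h=2\langle u,\zeta\rangle,\qquad (E_0-2N)h=2\langle u,Z\rangle .$$
The commutator of these two operators is $\partial_e$. So, as distributions,
$$ch+\langle u,\zeta\rangle=(\partial_e-2c)\langle u,Z\rangle-(E_0-2N)\langle u,\zeta\rangle.$$
Test this against a fixed nonnegative cutoff equal to $1$ on $B_{1/2}$. Since $\int_{B_{1/2}}h\ge2^{-m-2}$, we get $|c|\le C(\|Z\|+\|\zeta\|)$. This proves Step 1.

Now take coordinates $(x',y)\in\mathbb R^2\times\mathbb R^k$ with $y$ along $e_1,\dots,e_k$. Let $(\varrho,\theta)$ be polar coordinates for $x'$. By Step 1 it suffices to prove
$$1/Q-N\le C\omega,\qquad\text{where }\omega=\|Z\|^2+\|D_yu\|^2.$$

*Step 2: the terms of order $\sqrt\omega$ cancel.*

Put
$$z=\varrho u_\varrho-Nu=Z-y\cdot D_yu,\qquad G=|u_\theta|^2-N^2h,$$
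so that $\|z\|^2\le2\omega$. For $\phi\in C_c^\infty(B_1)$ independent of $\theta$, put
$$\mathcal L(\phi)=\int\Big(\frac{\phi_\varrho}\varrho\langle u,z\rangle+\langle u,\nabla_y\phi\cdot D_yu\rangle\Big).$$
Below, the constants in $O(\omega)$ depend on $\|\phi\|_{C^2}$.

Identity (2) with $X=(\phi x',0)$ reads
$$\int\frac{\phi_\varrho}\varrho\big(|u_\theta|^2-|\varrho u_\varrho|^2\big)+\int(2\phi+\varrho\phi_\varrho)|D_yu|^2=2\int\langle\varrho u_\varrho,\nabla_y\phi\cdot D_yu\rangle .$$
Substituting $\varrho u_\varrho=Nu+z$ gives
$$\int\frac{\phi_\varrho}\varrho\,G=2N\mathcal L(\phi)+O(\omega).\tag{10}$$

Suppose also that $\phi=0$ on $\{\varrho=0\}$, so that $\phi/\varrho^2$ is bounded. Identity (1) gives
$$\int\frac\phi{\varrho^2}\big(G+2N^2h+2N\langle u,z\rangle\big)+N\int\frac{\phi_\varrho}\varrho h=-\mathcal L(\phi)+O(\omega).$$
Integration by parts in $\varrho$ gives $\int\frac{\phi_\varrho}\varrho h=-2\int\frac\phi{\varrho^2}(Nh+\langle u,z\rangle)$. So the left side equals $\int\phi\varrho^{-2}G$. Eliminating $\mathcal L(\phi)$ by means of (10), we find
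$$\int\frac{\varrho\phi_\varrho+2N\phi}{\varrho^2}\,G=O(\omega).\tag{11}$$

*Step 3: a weight supported away from the axis.*

Fix a smooth, radially nonincreasing $\psi_0$ that equals $1$ on $B_{1/8}$ and is supported in $B_{1/4}$. Let $\phi_0$ be the compactly supported radial function with $\nabla\phi_0=\psi_0\,(x',y)$.

Then $\mathcal L(\phi_0)=\int\psi_0\langle u,Z\rangle$. This is an average over $s\in[\frac18,\frac14]$ of $(N(0,s)-N)\int_{B_s}h$. By (3), $|N(0,s)-N|\le C\|Z\|^2$ for these $s$. So (10) gives $\int\psi_0G=O(\omega)$.

Let $b\ge0$ be a fixed bump function supported in $(\frac14,\frac12)$, normalized so that $\int s^{2N+1}b(s)\,ds=1$. Put
$$\psi_1(\varrho,y)=b(\varrho)\int_0^\infty s^{2N+1}\psi_0(s,y)\,ds,\qquad\phi(\varrho,y)=\varrho^2\int_0^1s^{2N+1}(\psi_0-\psi_1)(s\varrho,y)\,ds.$$
This $\phi$ is smooth with $\|\phi\|_{C^2}\le C$, and it is supported in $\{\varrho\le\frac12,\ |y|\le\frac14\}$. It satisfies $\varrho\phi_\varrho+2N\phi=\varrho^2(\psi_0-\psi_1)$. So (11) gives
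$$\int\psi_1G=O(\omega).\tag{12}$$

*Step 4: conclusion.*

We may assume that $\omega$ is smaller than any fixed constant. If $\varepsilon$ and $\omega$ tend to $0$, any limit of the maps $u$ is a model with axis $\{\varrho=0\}$, by Lemma 3.2(c).

So, by Lemma 5.1(a), for small $\varepsilon$ and $\omega$ we have $\int\psi_1h\ge c>0$. Moreover, on each circle about the axis in $\{\frac14\le\varrho\le\frac12,\ |y|\le\frac14\}$, the map $u$ has $Q$ distinct, cyclically permuted values. These form one $2\pi Q$-periodic curve, whose mean is zero because $u$ is centered.

Wirtinger's inequality gives $\int|u_\theta|^2d\theta\ge Q^{-2}\int h\,d\theta$ on each such circle. With (12) this yields $(Q^{-2}-N^2)\int\psi_1h\le C\omega$, and (9) follows. ∎

## 6. A weighted covering estimate

Put $w(x,r)=r^{m-q}H(x,r)^{q/2}$. Since $q-q/Q=2$, formula (3) gives, for $s\le r$,
$$\frac{w(x,s)}{w(x,r)}=\Big(\frac sr\Big)^k\exp\Big(q\int_s^r\Big(\frac1Q-N(x,t)\Big)\frac{dt}t\Big)\le\Big(\frac sr\Big)^{m-q+qN(x,s)}.\tag{13}$$
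A number is *dyadic* if it equals $2^{-n}$ for an integer $n\ge0$.

**Proposition 6.1.** *There are a dyadic $\kappa\le\frac12$ and a constant $C$ with the following property. Let $u$ be a nonzero centered minimizer on $B_4$, and let $\mathcal F\subset B_1$ be finite. Let $r_x$, $x\in\mathcal F$, be dyadic radii such that the balls $B_{r_x}(x)$ are disjoint and $N(x,\kappa r_x)\ge\varepsilon_0$. Then*
$$\sum_{x\in\mathcal F}w(x,r_x)\le C\|u\|_{L^2(B_2)}^q.$$

We work in this setting for the rest of the section. A *node* is a pair $(F,r)$ with $\emptyset\ne F\subset\mathcal F$ and $r$ dyadic, such that $\operatorname{diam}F\le r/128$ and $r_x\le r$ for all $x\in F$. Its *weight* is $w(F,r)=\max_{x\in F}w(x,r)$.

A node is *cylindrical* if $(x,r)$ is $\varepsilon$-cylindrical for all $x\in F$. It is *terminal* if it equals $(\{x\},r_x)$.

**Lemma 6.2.** *There are $\varepsilon>0$ and $C_1\ge1$, independent of $\kappa$, such that every cylindrical node $(F,r)$ can be partitioned into nodes $(F_i,s_i)$, $s_i\le r$, with the following properties.*

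- *Their total weight is at most $C_1w(F,r)$.*
- *Those that are cylindrical and not terminal have total weight at most $\frac14w(F,r)$.*

*Proof.* Let $\delta$ be small, with $2\delta\le\delta_1(1)$, and take $\varepsilon$ from Lemma 5.2. Put $R=r/128$ and $\Delta(x,t)=(1/Q-N(x,t))_+$.

*The partition.* For $x\in F$, let $s_x$ be the largest dyadic $s\in[r_x,r]$ for which one of the following holds:

- (i) $s=r_x$;
- (ii) $(x,s)$ is not $\varepsilon$-cylindrical;
- (iii) $\int_s^r\Delta(x,t)\frac{dt}t\ge1$.

Put $\sigma_x=s_x/512$. The pair $(x,s)$ is $\varepsilon$-cylindrical for $s=r$ and for all dyadic $s\in(s_x,r]$. Therefore $|N(x,t)-1/Q|\le\delta$ on $[\sigma_x,32R]$, and (9) holds on $[\sigma_x,R]$.

By monotonicity, $\Delta\le\delta$ on $[\sigma_x,r]$. The maximality of $s_x$ then gives $\int_{s_x}^r\Delta\frac{dt}t\le2$. By (13),
$$w(x,s)\le e^{2q}(s/r)^k\,w(F,r)\qquad(s_x\le s\le r).\tag{14}$$

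Choose $x_1\in F$ with $s_1=s_{x_1}$ maximal, and let $F_1=\{x\in F:|x-x_1|\le s_1/256\}$. Repeat with $F\setminus F_1$, and so on. This partitions $F$ into nodes $(F_i,s_i)$ with centers $x_i$, and the balls $B_{\sigma_{x_i}}(x_i)$ are disjoint.

Lemma 4.2 applies to $\mu=\sum_i\sigma_{x_i}^k\delta_{x_i}$ and gives $\sum s_i^k\le Cr^k$. With (14) this proves the first assertion.

A node that is cylindrical and not terminal has a center that stopped because of (iii). Call such centers *bad*. For small $\delta$ they satisfy
$$\int_{\sigma_x}^R\Delta(x,t)\frac{dt}t\ge1-\delta\log128\ge\frac12.\tag{15}$$
By (14), it remains to show that $r^{-k}\mu(\text{bad})$ can be made arbitrarily small.

*Thin centers.* Fix $\vartheta<3^{-k}$. Call a center $x$ *thin* if $\mu(B_{t_x}(x))<\vartheta t_x^k$ for some $t_x\in[\sigma_x,R]$. Then $t_x>3\sigma_x$. Choose disjoint balls $B_{t_x/3}(x)$ whose triples cover the thin centers. Lemma 4.2 applies to these balls too, so
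$$\mu(\text{thin})\le\vartheta\sum t_x^k\le C\vartheta r^k.$$

*The other centers.* Let $x$ be a center that is not thin, and let $t\in[\sigma_x,R]$. Take $\bar y,\lambda_i,e_i$ as in Section 4, and put $\Pi=\bar y+\operatorname{span}(e_1,\dots,e_{k-1})$.

By (8), the points $y\in B_t(x)$ with $\operatorname{dist}(y,\Pi)\le at$ and $\sigma_y\le at$ have mass at most $Ca^{1-k}(at)^k$. For small $a=a(\vartheta)$ this is at most $\vartheta t^k/2$. The other points of $B_t(x)$ therefore have mass at least $\vartheta t^k/2$. Since $t^{-k-2}\int_{B_t(x)}\operatorname{dist}(y,\Pi)^2d\mu\le3\lambda_k$, we obtain
$$3\lambda_k+t^{-k}\int_{B_t(x)}\frac{\sigma_y^2}{t^2}\,d\mu(y)\ge\frac{a^2\vartheta}2.$$

Multiply this by $\Delta(x,t)$. In the first term use (9), then $\lambda_k\le\lambda_i\le C$ for $i\le k$, and then (6). In the second term use $\Delta\le\delta$. The result is
$$\Delta(x,t)\le C_\vartheta\Big[W(x,t)+t^{-k}\int_{B_t(x)}\Big(W(y,t)+\delta\frac{\sigma_y^2}{t^2}\Big)d\mu(y)\Big].$$

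Integrate against $\frac{dt}t\,d\mu(x)$. Every $y$ that occurs satisfies $\sigma_y\le t$, hence $\mu(B_t(y))\le C_0t^k$. So (15), Fubini's theorem and (5) give
$$\mu(\text{bad and not thin})\le C_\vartheta\int\int_{\sigma_y}^R\Big(W(y,t)+\delta\frac{\sigma_y^2}{t^2}\Big)\frac{dt}t\,d\mu(y)\le C_\vartheta\,\delta\,r^k.$$
Thus $\mu(\text{bad})\le(C\vartheta+C_\vartheta\delta)r^k$. Choose first $\vartheta$ and then $\delta$. ∎

Fix this $\varepsilon$. The next lemma is a cone-splitting argument in the spirit of Cheeger and Naber [CN].

**Lemma 6.3.** *For each dyadic $\rho\le\frac14$ there is a dyadic $\kappa\le\frac12$ with the following property. If a node $(F,r)$ is not cylindrical, then*
$$F^*=\{x\in F:\ r_x\le\rho r,\ \ N(x,\rho r)\le\tfrac32,\ \ N(x,r)-N(x,\rho r)\le\kappa\}$$
*can be partitioned into nodes of radius $\rho r$ with total weight at most $C(m)\rho^\gamma w(F,r)$.*

*Proof.* Take counterexamples with $\kappa_j\to0$. Choose $z\in F_j$ such that $(z,r)$ is not $\varepsilon$-cylindrical, and normalize so that $z=0$, $r=1$ and $H(0,\frac12)=1$. Then $N_{u_j}(0,\kappa_j)\ge\varepsilon_0$.

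For $x\in F_j^*\subset\overline B_{1/128}$ we have $\varepsilon_0\le N(x,\rho)\le N(x,1)\le2$. So the $u_j$ are bounded in $L^2(B_{3/4})$. By Lemma 3.2 we may assume that $u_j\to v\not\equiv0$ there, and that $F_j^*\to F_\infty$ in Hausdorff distance. Since $N_v(0,s)\ge\varepsilon_0$ for all $s$, we have $v(0)=0$.

For $x\in F_\infty$, the function $N_v(x,\cdot)$ is a positive constant on $[\rho,\frac58]$. Fix $x_0\in F_\infty$. On $B_{5/8}(x_0)\supset\overline B_{1/2}$, the map $v$ agrees with a cone, of degree $\alpha$ and with spine $V$ of codimension $d$. By Lemma 3.3(a), $F_\infty\subset x_0+V$ and $N_v(\cdot,\rho)=\alpha$ on $F_\infty$.

If this cone were a model, $v(0)=0$ would put $0$ on its axis. Then $(0,1)$ would be $\varepsilon$-cylindrical for large $j$, which is false. So $d-q+q\alpha\ge\gamma$ by Lemma 5.1.

For large $j$, the set $F_j^*$ lies within $\rho$ of $x_0+V$. It can therefore be partitioned into $C(m)\rho^{d-m}$ nodes of radius $\rho$. By (13), each has weight at most $2\rho^{m-q+q\alpha}w(F_j,1)$. The total is at most $2C(m)\rho^\gamma w(F_j,1)$, a contradiction. ∎

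**Proof of Proposition 6.1.** Put $\bar N=\min(N,2)$. For a large constant $A$, define
$$S(F,r)=\sum_{x\in F}w(x,r_x)\,e^{-A\bar N(x,r)}.$$
Let $M$ be the maximum of $S(F,r)/w(F,r)$ over the finitely many nodes. Since $\bar N$ is monotone, $S(F,r)\le\sum_iS(F_i,s_i)$ for any partition into nodes with $s_i\le r$.

Suppose that $(F,r)$ is not cylindrical. Divide $F$ successively into four classes, and estimate weights by (13).

1. *Points with $r_x>\rho r$.* There are at most $C\rho^{-m}$ of them, and they contribute at most $C_\rho w(F,r)$ to $S$.
2. *Points with $N(x,\rho r)>\frac32$.* They form at most $C\rho^{-m}$ nodes of radius $\rho r$, of total weight at most $C\rho^{q/2}w(F,r)$.
3. *The set $F^*$.* It forms nodes of total weight at most $C\rho^\gamma w(F,r)$, by Lemma 6.3.
4. *The remaining points.* They form nodes of radius $\rho r$ and total weight at most $C\rho^{-q}w(F,r)$. They satisfy $\bar N(x,r)\ge\bar N(x,\rho r)+\kappa$.

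Therefore
$$S(F,r)\le\Big[C_\rho+C\big(\rho^{q/2}+\rho^\gamma+\rho^{-q}e^{-A\kappa}\big)M\Big]w(F,r),$$
where we may assume $C_\rho\ge1$. Choose $\rho$, then $\kappa$ from Lemma 6.3, and then $A$, so that the coefficient of $M$ is at most $1/(4C_1)$.

Suppose instead that $(F,r)$ is cylindrical. Lemma 6.2 and the bound just proved give
$$S(F,r)\le\Big[C_1\Big(C_\rho+\frac M{4C_1}\Big)+\frac M4\Big]w(F,r).$$

Hence $M\le C_1C_\rho+M/2$, so $M\le C$. Finally, $\mathcal F$ can be partitioned into $C(m)$ nodes of radius $1$, each of weight at most $\|u\|_{L^2(B_2)}^q$, and $e^{-A\bar N}\ge e^{-2A}$. ∎

## 7. Proof of Theorem B

We use induction on $Q$. Fix $q'$ with $q_Q<q'<q_{Q-1}$, where $q_1=\infty$. By the induction hypothesis, or by the estimates for harmonic functions, a minimizer that splits on $B_{2r}$ satisfies
$$r^{-m}\int_{B_r}|Du|^{q'}\le C\Big(r^{-m}\int_{B_{2r}}|Du|^2\Big)^{q'/2}.\tag{16}$$

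After subtracting the barycenter, scaling and covering, it suffices to prove
$$|\{x\in B_1:|Du|>\lambda\}|\le C\lambda^{-q}\|Du\|_{L^2(B_8)}^q$$
for a nonzero centered minimizer defined near $\overline B_8$.

If $N(0,8)\le\varepsilon_0$, this follows from Lemma 3.1 and (16). Otherwise $\|u\|_{L^2(B_8)}\le C\|Du\|_{L^2(B_8)}$. We then normalize $\|u\|_{L^2(B_8)}=1$ and must prove the bound $C\lambda^{-q}$.

By the proof of Theorem C, $u(x)\ne0$ for a.e. $x\in B_1$. At such a point $N(x,0+)=0$, by (3). Let $t_x$ be the largest dyadic $t\le\kappa$ with $N(x,t)\le\varepsilon_0$, and put $a_x=H(x,t_x)^{1/2}/t_x$. Lemma 3.1, (16) and Caccioppoli's inequality give
$$\int_{B_{t_x/8}(x)}|Du|^{q'}\le Ct_x^ma_x^{q'}.\tag{17}$$

Let $\Omega_\lambda\subset B_2$ be the union of the balls $B_{t_x}(x)$ with $a_x>\lambda$. We claim that
$$|\Omega_\lambda|\le C\lambda^{-q}.\tag{18}$$
This is trivial for $\lambda\le\kappa^{-1-m/2}$. For larger $\lambda$, the inequality $a_x>\lambda$ forces $t_x<\kappa$. Then $r_x=2t_x/\kappa$ is dyadic, $N(x,\kappa r_x)>\varepsilon_0$, and $w(x,r_x)\ge(\kappa\lambda/2)^qr_x^m$. By Proposition 6.1, every disjoint family of these balls $B_{r_x}(x)$ satisfies $\sum r_x^m\le C\lambda^{-q}$. Vitali's covering lemma gives (18).

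Now choose disjoint balls $B_{t_x/40}(x)$ whose fivefold dilates cover almost all of $B_1$. By (17), Chebyshev's inequality and (18),
$$|\{x\in B_1:|Du|>\lambda\}|\le C\sum_xt_x^m\min\{1,(a_x/\lambda)^{q'}\}\le C\sum_{n\ge0}2^{-nq'}|\Omega_{2^{-n}\lambda}|\le C\lambda^{-q}.$$
The last sum converges because $q'>q$. ∎

## 8. Proof of Theorem A

Existence and the bound $\int_U|Du|^p\le CL^p$ were proved in Section 2. For $p>m$, part (1) follows from Morrey's inequality applied to the functions $\mathcal G(u,T)$. So assume $1<p\le m$. Constants may now depend on $p$.

For $x\in\overline U$ and $r\le1$, the set $K_r(x)=U\cap B_r(x)$ is convex and contains a ball of radius $r/2$. It is therefore uniformly bi-Lipschitz to $B_r$.

Place a given boundary point at $0$, with $U\subset\{x_m>0\}$, and write
$$K_r=K_r(0),\qquad\Theta(r)=r^{p-m}\int_{K_r}|Du|^p.$$
In Steps 1–3 we assume only that $u$ minimizes on $K_R$ for some $R\le1$, and that its trace $g$ on $\partial U\cap B_R$ is $L$-Lipschitz.

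**Step 1: higher integrability.** Let $x\in\overline U$ with $B_{2r}(x)\subset B_R$. Compare $u$ on $K_t(x)$ with the extension given by (K4), and average over $t\in(r,2r)$. For every $T$ and every $\eta>0$ we get
$$\begin{aligned}\int_{K_r(x)}|Du|^p\le{}&\eta\int_{K_{2r}(x)}|Du|^p+C_\eta L^pr^m\\&+C_\eta\Big(r^{-p}\int_{K_{2r}(x)}\mathcal G(u,T)^p+r^{1-p}\int_{\partial U\cap B_{2r}(x)}\mathcal G(u,T)^p\Big).\end{aligned}\tag{19}$$

Put $s=mp/(m+p-1)\in(1,p)$, and choose $T$ by (K1). The scalar Sobolev and trace inequalities bound the last bracket by $Cr^m\big(r^{-m}\int_{K_{2r}(x)}|Du|^s\big)^{p/s}$.

Thus $|Du|\mathbf 1_U+L$ satisfies a reverse Hölder inequality on increasing balls, with an arbitrarily small multiple of its $p$-th power on the right. Gehring's lemma [G, Chapter V, Proposition 1.1] gives $p_1>p$ with
$$\Big(r^{-m}\int_{K_r}|Du|^{p_1}\Big)^{1/p_1}\le C\Big(r^{-m}\int_{K_{2r}}|Du|^p\Big)^{1/p}+CL\qquad(2r\le R).\tag{20}$$
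The same argument applies on interior balls. This proves the $L^{p_1}$ bound in part (1).

**Step 2: Hölder continuity.** We claim that for some $\alpha>0$,
$$\Theta(r)\le C(r/R)^{p\alpha}\big(\Theta(R)+L^pR^p\big).\tag{21}$$
For $p=m$ this follows from (20) and Hölder's inequality.

For $p<m$ we use a cone with displaced vertex, as in Hardt and Lin [HL]. Let $z=are_m$ with $0<a<\frac14$, and extend $u|_{\partial K_r}$ so that it is constant on rays from $z$. Let $\nu$ be the outer normal. Minimality gives, for a.e. $r$,
$$(m-p)\int_{K_r}|Du|^p\le\int_{\partial K_r}\frac{|x-z|^p}{((x-z)\cdot\nu)^{p-1}}\,|D_{\rm tan}u|^p.$$
On $\partial U$ we have $(x-z)\cdot\nu\ge ar$, so this part contributes at most $C_aL^pr^m$. On $\partial B_r$ the fraction is at most $r(1-ax_m/r+Ca^2)$. Hence
$$\Theta'(r)\ge r^{p-m}\int_{U\cap\partial B_r}\Big(\frac{ax_m}r-Ca^2\Big)|Du|^p-C_aL^pr^{p-1}.$$

By (20), for $0<b<1$ and $2r\le R$,
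$$r^{p-m}\int_{K_r\cap\{x_m<br\}}|Du|^p\le Cb^{1-p/p_1}\big(\Theta(2r)+L^pr^p\big).$$
Integrating the bound for $\Theta'$ over $(r/2,r)$ therefore gives
$$(1-2^{p-m}ab)\,\Theta(r/2)\le(1-ab+Ca^2)\,\Theta(r)+Cab^{2-p/p_1}\,\Theta(2r)+C_aL^pr^p.$$
Choose $b$ small, and then $a$ small. Since $2^{p-m}<1$, we get
$$\Theta(r/2)\le\vartheta\max\{\Theta(r),\Theta(2r)\}+CL^pr^p\qquad\text{with }\vartheta<1 .$$
Iteration proves (21).

Apply (21) at all nearby boundary points, and (K3) on the balls $B_t(x)$ with $t=\operatorname{dist}(x,\partial U)$. Decrease $\alpha$ if necessary. Chaining along these balls gives
$$\mathcal G(u(x),u(y))\le C\big(|x-y|/R\big)^\alpha\big(\Theta(R)^{1/p}+LR\big)\qquad(x,y\in\overline K_{R/4}).\tag{22}$$
Together with (K3), this completes the proof of part (1).

**Step 3: improved decay for $p=2$.** Put $\Phi(r)=\Theta(r)^{1/2}+Lr$. We prove by induction on $Q$ that
$$\Phi(r)\le C(r/R)^{7/8}\,\Phi(R)\qquad(r\le R).\tag{23}$$
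Normalize $\Phi(R)=1$. Let $d$ be the diameter of the support of $g(0)$. Translate the target so that $|g(0)|\le\sqrt Q\,d$.

By (1), $\Delta|u|^2=2|Du|^2\ge2|\nabla|u||^2$, so $|u|$ is subharmonic. By (22), $|u|\le|g(0)|+C$ on $K_{R/4}$. On $\partial U\cap B_R$ we have $|u|\le|g(0)|+|x|/R$.

For large $C(m)$, the function $|x|^{7/8}+C(m)x_m^{7/8}$ is superharmonic on $\{x_m>0\}$. The maximum principle gives $|u|\le C(d+(r/R)^{7/8})$ on $K_r$ for $r\le R/4$. Now (19) with $T=0$ gives
$$\Theta(r)\le\tfrac18\Theta(2r)+C\big(d+(r/R)^{7/8}\big)^2\qquad(r\le R/8).$$
By iteration, $\Phi(r)\le C(d+(r/R)^{7/8})$ for all $r\le R$. This proves (23) when $d=0$, and in particular when $Q=1$.

If $d>0$, put $r_1=R\min\{1,d^{8/7}\}$. Then (23) holds for $r\ge r_1$, and $\Phi(r_1)\le Cd$. By (22) applied on $K_{r_1}$, we have $\mathcal G(u,g(0))\le d/(8Q)$ on $K_{cr_1}$ for some $c=c(m,Q)>0$.

So $u$ splits on $K_{cr_1}$ into two minimizing maps with fewer values, whose traces on $\partial U$ are $L$-Lipschitz. The induction hypothesis gives $\Phi(r)\le C(r/r_1)^{7/8}\Phi(r_1)$ for $r\le r_1$. This proves (23).

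**Step 4: summation.** Let $u$ solve (P) with $p=2$. For dyadic $t$, cover $\{x\in U: t/2<\operatorname{dist}(x,\partial U)\le t\}$ by $Ct^{1-m}$ balls of radius $t/8$ centered in this set. By (23) and the bound on the total energy, the average of $|Du|^2$ over each doubled ball is at most $CL^2t^{-1/4}$. Theorem B gives
$$|\{x\in U:|Du|>\lambda\}|\le C(L/\lambda)^q\sum_{t\text{ dyadic}}t^{1-q/8}.$$
The sum converges because $q\le4$. This proves part (2). ∎
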